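\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\codim}{\operatorname{codim}}

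\begin{document}

\title[Affine zastava and the Atiyah--Jones conjecture]
{Affine zastava and the Atiyah--Jones conjecture for all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Atiyah--Jones conjecture for every compact simple Lie group. The map from the moduli space of framed instantons of charge $k$ to the triple loop space of the group is $(c(k+1)-1)$-connected, where $c$ is $1$, $2$, $3$, $4$, $5$, $6$, $8$ or $12$ according to the type. This range is the best possible for every $k$, except perhaps in types $G_2$ and $F_4$. The proof uses factorization, and the flatness of the integrable system on the affine zastava space. It also gives stability theorems for monopoles and calorons.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BFN} Braverman, Finkelberg and Nakajima compared Coulomb branches of quiver gauge theories with moduli spaces of gauge theory: monopoles for quivers of finite type, calorons and instantons for quivers of affine type. Two properties of these moduli spaces drive the comparison. They factorize over a space of divisors on the affine line, and the projection to that space is flat. Here we show that the same two properties answer the basic question about the topology of the moduli spaces, asked by Atiyah and Jones \cite{AJ}.

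We begin with instantons. Let $K$ be a compact, simply connected, simple Lie group, and let $\CM_k$ be the moduli space of framed $K$-instantons of charge $k$ on $S^4$. The space of all framed connections modulo gauge transformations is homotopy equivalent to the component $\Omega^3_kK$ of the triple loop space. Thus we have a map
\[
  \iota_k\colon\CM_k\to\Omega^3_kK.
\]
The Atiyah--Jones conjecture says that $\iota_k$ is a homotopy equivalence in a range of dimensions which tends to infinity with $k$. Let $c$ be the least positive integer with $\pi_{c+3}(K)\ne0$. Its values are classical \cite{Mim}:
\begin{equation}\label{eq:c}
\begin{array}{c|cccccccc}
K&\Sp(n),\,n\ge1&\SU(n),\,n\ge3&G_2&\Spin(n),\,n\ge7&F_4&E_6&E_7&E_8\\ \hline
c&1&2&3&4&5&6&8&12
\end{array}
\end{equation}
Our main result (Theorem~\ref{thm:main}) is that
\[
  \iota_k\ \text{ is }\ \bigl(c(k+1)-1\bigr)\text{-connected}.
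\]
So the range is $k$ for $\SU(2)=\Sp(1)$, $2k+1$ for $\SU(n)$, $4k+3$ for $\Spin(n)$, and $12k+11$ for $E_8$. We also show (Theorem~\ref{thm:sharp}) that $\iota_k$ is not $c(k+1)$-connected for any $k$, provided that $K\ne G_2,F_4$.

In the literature, the limit $k\to\infty$ was determined by Taubes \cite{Tau} and Gravesen \cite{Gra}. The conjecture itself was proved for $\SU(2)$ by Boyer, Hurtubise, Mann and Milgram \cite{BHMM93}, with the range $\lfloor k/2\rfloor-2$. Kirwan \cite{Kir} and Tian \cite{Tian} treated $\SU(n)$, and Tian the other classical groups. We know of no earlier proof for an exceptional group, and of no earlier determination of the optimal range for any fixed $K$. The model for all such results is Segal's theorem on rational functions \cite{Seg}.

To explain the proof, regard an instanton as a based map from $\BP^1$ to the thick affine Grassmannian. Its first Pl\"ucker coordinate is a polynomial $q_0$ of degree $k$, whose roots are the jumping lines. The argument of \cite{BHMM93} stratifies $\CM_k$ by the multiplicities of these roots. We use instead the first $N+1$ Pl\"ucker coordinates $q_0,\dots,q_N$, chosen along a chain in the affine Dynkin diagram, and we stratify only by their \emph{common} roots. This is the way Segal treated maps to $\BP^N$, and we borrow his use of Poincar\'e duality. Two new facts make it work for instantons. First, the space $\CM_k$ is locally trivial along the strata (Proposition~\ref{prop:trivial}). The reason is that factorization can be applied to any linear combination $q_0+\sum t_aq_a$. Second, a common root costs codimension at least $b$, where $b$ is the length of the unbranched part of the chain (Proposition~\ref{prop:codim}). This follows from the flatness theorem for the affine zastava \cite{BFG}, which is also the geometric input in \cite[Theorem~3.22]{BFN}. The two facts give the slope $\min(2N-1,2b)$, and this number is $c$.

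The method also applies to based maps into full flag varieties of finite or affine type, that is, to monopoles and calorons. These are the spaces attached in \cite{BFN} to unframed quivers. We prove (Theorem~\ref{thm:zastava}) that their homology is stable in degrees below the smallest component of the dimension vector. For flag varieties of finite type, earlier stability theorems are in \cite{Gue,BHMM94}.

\begin{Remark}
For $G_2$ and $F_4$ we do not know whether our range is optimal when $k>0$. For calorons we prove stability, but we do not identify the limit. For instantons and monopoles the limit is taken from \cite{Gra}.
\end{Remark}

Here is the plan. Section~\ref{sec:geom} contains the algebraic geometry. In \S\ref{sec:stab} we prove the main theorem and its optimality. Monopoles and calorons are treated in \S\ref{sec:mono}.

\subsection*{Notation}
Varieties are complex and carry the classical topology. The complexification of $K$ is $G$, and $B$ is a Borel subgroup of $G$. We identify $\BA^{(j)}=\operatorname{Sym}^j\BA^1$ with the space of monic polynomials of degree $j$ in a variable $x$. A map is \emph{$m$-connected} if it is bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$. Dynkin diagrams are numbered as in Bourbaki, and the affine vertex is $0$.

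\section{Instantons and zastava}\label{sec:geom}

\subsection{Flag schemes}
We recall some facts from \cite{Kas,BFG}. Consider the untwisted affine Kac--Moody algebra of $G$, with loop variable $y$, set of vertices $I$, simple roots $\alpha_i$ and fundamental weights $\Lambda_i$. For a dominant weight $\lambda$ let $V(\lambda)$ be the integrable irreducible module with highest weight vector $v_\lambda$. Let $\widehat V(\lambda)$ be the product of its weight spaces, and let $v_\lambda^*$ be the functional taking the coefficient of $v_\lambda$.

Let $\Fl$ be the Kashiwara flag scheme, with base point $o$. It is covered by open subsets $\dot wN_-\cdot o\cong N_-$. Here $\dot w$ represents an element of the affine Weyl group, and $N_-$ is the pro-unipotent group of negative roots. The matrix coefficient $v^*_\lambda(gv_\lambda)$ defines a section $\Delta_\lambda$ of a line bundle on $\Fl$. Writing $\Delta_i=\Delta_{\Lambda_i}$, we have
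\begin{equation}\label{eq:mult}
  \Delta_\lambda=\prod_{i\in I}\Delta_i^{\langle\lambda,\alpha_i^\vee\rangle}.
\end{equation}

Put $V=V(\Lambda_0)$ and $v_0=v_{\Lambda_0}$. The thick affine Grassmannian $\Gr=G(\!(y^{-1})\!)/G[y]$ is a closed subscheme of the scheme of lines in $\widehat V$, with base point $\BC v_0$. The projection $\Fl\to\Gr$ is a locally trivial fibration with fiber $G/B$. The open subset $\{v_0^*\ne0\}$ of $\Gr$ is a free orbit of the group $U_-=\ker(G[[y^{-1}]]\to G)$.

\subsection{Based maps}
A map from $\BP^1$ is \emph{based} if it sends $\infty$ to the base point. For $\gamma=\sum\gamma_i\alpha_i^\vee$ with $\gamma_i\ge0$, let $Z^\gamma$ be the space of based maps $\BP^1\to\Fl$ of degree $\gamma$. It is the open part of the affine zastava space formed by genuine maps, and it is a smooth variety of dimension $2|\gamma|$, where $|\gamma|=\sum\gamma_i$. For $f\in Z^\gamma$ the pullback of $\Delta_i$ is a monic polynomial $\Delta_i(f)$ of degree $\gamma_i$. These polynomials form the integrable system
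\[
  \pi_\gamma\colon Z^\gamma\to\BA^\gamma=\prod_{i\in I}\BA^{(\gamma_i)}.
\]

\begin{Theorem}[{\cite[Corollary~15.4 and \S15.6]{BFG}}]\label{thm:flat}
Every fiber of $\pi_\gamma$ has dimension $|\gamma|$. In particular, the preimage of a subvariety of codimension at least $e$ has codimension at least $e$.
\end{Theorem}

The space of based maps $\BP^1\to\Gr$ of degree $k$ is the moduli space of $G$-bundles on $\BP^1\times\BP^1$ of second Chern class $k$, trivialized along the two lines at infinity \cite{Ati,BFG}. It is a smooth variety of pure dimension $2h^\vee k$, where $h^\vee$ is the dual Coxeter number. It is identified with the instanton moduli space $\CM_k$ by \cite{Don} for classical groups and by \cite{Ban} in general. From now on $\CM_k$ denotes this variety. The map $\iota_k$ sends a framed bundle to its classifying map $S^4=S^2\wedge S^2\to BG$.

Every $f\in\CM_k$ has a unique lift to a nowhere vanishing polynomial
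\[
  \tilde f\colon\BA^1\to\widehat V,\qquad \tilde f(x)=x^kv_0+\text{lower order terms}.
\]
The roots of the monic polynomial $q_0=v_0^*\circ\tilde f$ are called the \emph{poles} of $f$.

\subsection{Factorization}\label{subsec:fact}
The bundle attached to $f$ is canonically trivial on the complement of the lines $\{x\}\times\BP^1$ through the poles. Therefore, if $f'\in\CM_j$ and $f''\in\CM_n$ have no common pole, they can be glued to a point $f'*f''\in\CM_{j+n}$. Near the poles of $f'$ it has the form $u\cdot f'$ with a regular $U_-$-valued function $u$, and similarly for $f''$. This operation is associative and commutative. It identifies the subset of $\CM_j\times\CM_n$ where the poles are disjoint with the base change of $\CM_{j+n}$ to $(\BA^{(j)}\times\BA^{(n)})_{\mathrm{disj}}$; see \cite[\S2]{BFG}. The spaces $Z^\gamma$ factorize in the same way over $\BA^\gamma$, with $N_-$ in place of $U_-$.

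\subsection{A chain of simple roots}\label{subsec:chain}
We fix vertices $i_0=0,i_1,\dots,i_{N-1}$ and an integer $b\le N$ as follows.
\[
\begin{array}{c|l|cc|c}
K&i_0,\dots,i_{N-1}&N&b&\min(2N-1,2b)\\ \hline
\Sp(n),\ n\ge1&0&1&1&1\\
\SU(n),\ n\ge3&0,1&2&1&2\\
G_2&0,2&2&2&3\\
\Spin(n),\ n\ge7&0,2,1&3&2&4\\
F_4&0,1,2&3&3&5\\
E_6&0,2,4,3&4&3&6\\
E_7&0,1,3,4,2&5&4&8\\
E_8&0,8,7,6,5,4,2&7&6&12
\end{array}
\]
The last column is the number $c$ of \eqref{eq:c}. The following two properties are read off from the affine Dynkin diagrams.
\begin{enumerate}
\item[(C1)] The vertices $i_0,\dots,i_{N-1}$, in this order, form a subdiagram of type $A_N$.
\item[(C2)] All neighbors of $i_0,\dots,i_{b-2}$ belong to $\{i_0,\dots,i_{b-1}\}$.
\end{enumerate}

By (C1) a group $S=\SL(N+1)$ acts on $\widehat V$ and on $\Gr$. The $S$-module $E$ generated by $v_0$ is the standard one. It has a basis $v_0,\dots,v_N$ of weights
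\[
  \mu_a=\Lambda_0-\alpha_{i_0}-\dots-\alpha_{i_{a-1}}\qquad(0\le a\le N),
\]
and $\BP(E)=\BP^N$ is contained in $\Gr$.

Give the weight space $V_\mu$ the degree equal to the number of simple roots in $\Lambda_0-\mu$ which do not belong to the chain. This grading is preserved by $S$, and its part of degree zero is $E$. So we have an $S$-equivariant projection $(v_0^*,\dots,v_N^*)\colon\widehat V\to E$.

For $u\in U_-$ the operator $u-1$ strictly increases the multiplicity of $\alpha_0$ in $\Lambda_0-\mu$. This multiplicity is $0$ only for the line $\BC v_0$, and it is $1$ for $v_1,\dots,v_N$. Hence
\begin{equation}\label{eq:unip}
  v_0^*\circ u=v_0^*,\qquad v_a^*\circ u\in v_a^*+\BC v_0^*\quad(1\le a\le N).
\end{equation}

\subsection{Projection to quasimaps}
Let $\CQ_k$ be the affine space of tuples $q=(q_0,\dots,q_N)$ of polynomials, where $q_0$ is monic of degree $k$ and the other entries have degree less than $k$. The open subset $\Rat_k\subset\CQ_k$ of tuples without a common root is the space of based maps $\BP^1\to\BP^N$ of degree $k$. Let $\CQ_{k,j}$ be the locus where the greatest common divisor has degree $j$. Then
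\[
  \BA^{(j)}\times\Rat_{k-j}\xrightarrow{\ \sim\ }\CQ_{k,j},\quad(D,r)\mapsto D\cdot r,
  \qquad\codim\CQ_{k,j}=Nj.
\]
At a simple root of $q_0$, the vector in $\BC^N$ formed by the residues of $q_1/q_0,\dots,q_N/q_0$ is called the \emph{label} of the root. In particular $\Rat_1=\BA^1\times(\BC^N\setminus0)$.

We define
\[
  \rho\colon\CM_k\to\CQ_k,\quad f\mapsto(v_0^*\circ\tilde f,\dots,v_N^*\circ\tilde f),
  \qquad\CM_{k,j}=\rho^{-1}(\CQ_{k,j}).
\]
For tuples $q'$, $q''$ with $q'_0$ and $q''_0$ coprime, define $q=q'*q''$ by
\[
  q_0=q'_0q''_0,\qquad q_a/q_0=q'_a/q'_0+q''_a/q''_0\quad(1\le a\le N).
\]
By \eqref{eq:unip}, gluing does not change the principal parts of the functions $q_a/q_0$. Therefore
\begin{equation}\label{eq:glue}
  \rho(f'*f'')=\rho(f')*\rho(f'').
\end{equation}

\begin{Lemma}\label{lem:retract}
\textup{(1)} The space $\CM_{k,0}$ admits a deformation retraction onto $\Rat_k\subset\CM_k$ which preserves the fibers of $\rho$.

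\textup{(2)} The map $\rho\colon\CM_{1,0}\to\Rat_1$ is a locally trivial fibration.
\end{Lemma}

\begin{proof}
(1) For $t\in\BC$ let $\tau(t)$ act by $t^m$ on the part of $\widehat V$ of degree $m$ in the grading of \S\ref{subsec:chain}. For $t\ne0$ it preserves $\Gr$ and its base point, and $\tau(0)$ is the projection to $E$. If $f\in\CM_{k,0}$, then $\tau(t)\tilde f$ vanishes nowhere, even for $t=0$. Since $\Gr$ is closed, it defines a based map to $\Gr$. Now let $t$ go from $1$ to $0$.

(2) The translations of $\BA^1$ act on $\CM_1$. So does the subgroup $\GL(N)\subset S$ which preserves $\BC v_0$ and the span of $v_1,\dots,v_N$. Together they act transitively on $\Rat_1$, and $\rho$ is equivariant.
\end{proof}

\begin{Proposition}\label{prop:trivial}
Let $D\in\BA^{(j)}$ and $n=k-j$. Then $\rho$ is a locally trivial fibration over $D\cdot\Rat_n$.
\end{Proposition}

\begin{proof}
Let $A\cong\BC^N$ be the subgroup of $S$ acting on $E$ by $v_0\mapsto v_0$ and $v_a\mapsto v_a+t_av_0$ for $a\ge1$. It fixes the base point of $\Gr$, hence acts on $\CM_k$. The map $\rho$ is equivariant for the action
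\[
  (q_0,q_1,\dots,q_N)\mapsto\Bigl(q_0+\sum t_aq_a,\ q_1,\dots,q_N\Bigr)
\]
on $\CQ_k$, and this action preserves $D\cdot\Rat_n$.

Fix $r\in\Rat_n$. As the $r_a$ have no common root, Bertini's theorem shows that for generic $(t_a)$ the polynomial $r_0+\sum t_ar_a$ has simple roots, none of which is a root of $D$. Using $A$, we may assume that $r_0$ itself has this property. Then every $r'$ in a small neighborhood $\mathcal U$ of $r$ is a product $r'^{(1)}*\dots*r'^{(n)}$, where the factors $r'^{(s)}\in\Rat_1$ depend holomorphically on $r'$. The functions $r'_a/r'_0$ are regular at the roots of $D$. Hence
\[
  D\cdot r'=(D,0,\dots,0)*r'^{(1)}*\dots*r'^{(n)}.
\]
By factorization and \eqref{eq:glue}, the space $\rho^{-1}(D\cdot\mathcal U)$ is the product of two factors. The first is the fiber $\rho^{-1}(D,0,\dots,0)\subset\CM_j$, which does not depend on $r'$. The second is the pullback to $\mathcal U$ of $(\CM_{1,0})^n\to(\Rat_1)^n$, which is locally trivial by Lemma~\ref{lem:retract}(2).
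\end{proof}

\subsection{Common roots}
We now estimate the size of the strata.

\begin{Proposition}\label{prop:codim}
The subvariety $\CM_{k,j}$ has codimension at least $bj$ in $\CM_k$.
\end{Proposition}

We first prove two lemmas, which transfer the question to $Z^\gamma$.

\begin{Lemma}\label{lem:minor}
Let $f\in Z^\gamma$, let $\bar f\in\CM_k$ be its composition with $\Fl\to\Gr$, and let $D$ be the greatest common divisor of the entries of $\rho(\bar f)$.
\begin{enumerate}
\item $D$ divides $\Delta_{i_s}(f)$ for $0\le s<b$.
\item Every root of $D$ is a root of $\Delta_i(f)$ for some $i\notin\{i_0,\dots,i_{b-1}\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $0\le s\le b$. The span of $v_0,\dots,v_s$ is stable under all raising operators. Indeed, those in the chain act as in the standard representation, and the others kill $E$. Hence $v_0\wedge\dots\wedge v_s$ is a highest weight vector in $\bigwedge^{s+1}V$, of weight $\lambda_s=\mu_0+\dots+\mu_s$. By complete reducibility it generates a copy of $V(\lambda_s)$. The restriction of $v_0^*\wedge\dots\wedge v_s^*$ to this copy is $v_{\lambda_s}^*$.

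Near any point of $\BA^1$ we can write $f=g\cdot o$, with $g$ a regular function with values in some $\dot wN_-$. Then, up to a unit,
\[
  \Delta_{\lambda_s}(f)=\det\bigl(v_a^*(gv_{a'})\bigr)_{0\le a,a'\le s}.
\]
The entries of this matrix are regular. Its column $a'=0$ is a unit times $(q_0,\dots,q_s)$, where $q=\rho(\bar f)$. Therefore $D$ divides $\Delta_{\lambda_s}(f)$.

By (C1) we have $\langle\lambda_s,\alpha_{i_a}^\vee\rangle=\delta_{s,a}$ for $0\le a<N$. If $s<b$, then $(s+1)\Lambda_0-\lambda_s$ is a combination of $\alpha_{i_0},\dots,\alpha_{i_{b-2}}$. So by (C2) the weight $\lambda_s$ is orthogonal to every simple coroot outside the chain. Now \eqref{eq:mult} gives $\Delta_{\lambda_s}=\Delta_{i_s}$, which proves (1). For $s=b$, formula \eqref{eq:mult} expresses $\Delta_{\lambda_b}$ as a monomial in the $\Delta_i$ with $i\notin\{i_0,\dots,i_{b-1}\}$. This proves (2).
\end{proof}

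\begin{Lemma}\label{lem:lift}
For every $\bar f\in\CM_k$ there are a degree $\gamma$ and a lift $f\in Z^\gamma$ of $\bar f$ such that the projection $Z^\gamma\to\CM_k$ is smooth at $f$.
\end{Lemma}

\begin{proof}
The pullback of $\Fl\to\Gr$ by $\bar f$ is a Zariski locally trivial $G/B$-bundle on $\BP^1$. It has a section, and its fibers are rationally connected. By \cite{KMM} it therefore has a section $f$ with ample normal bundle $\mathcal N$ through any given point. We take this point to be $o$, in the fiber over $\infty$. Since $H^1(\BP^1,\mathcal N(-\infty))=0$, every infinitesimal deformation of $\bar f$ as a based map lifts to one of $f$. (Compare \cite[Remark~3.19]{BFN}.)
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:codim}]
By Lemma~\ref{lem:lift}, it is enough to show that the preimage of $\CM_{k,j}$ in every $Z^\gamma$ has codimension at least $bj$. By Theorem~\ref{thm:flat}, it is enough to show that $\pi_\gamma$ maps this preimage into a subvariety of $\BA^\gamma$ of codimension at least $bj$.

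Suppose that $D$ has $l$ distinct roots. Fix their multiplicities, and for each root fix a vertex $i$ as in Lemma~\ref{lem:minor}(2). There are finitely many such choices. When the roots are given, parts (1) and (2) of that lemma concern disjoint sets of polynomials. They impose $bj$ and $l$ independent affine linear conditions respectively, unless they cannot be satisfied at all. Letting the $l$ roots vary, we obtain a locus of codimension at least $(bj+l)-l=bj$.
\end{proof}

\section{Stability for instantons}\label{sec:stab}

\subsection{The stabilization map}\label{subsec:sigma}
Fix an open ball $\mathbb B\subset\BC^N\setminus0$. For $k\ge1$ let $W_k\subset\CQ_k$ be the open subset defined by the following condition: exactly one root of $q_0$, counted with multiplicity, has maximal real part, and its label lies in $\mathbb B$. We put $W_0=\emptyset$, and
\[
  \mathcal V_k=\rho^{-1}(W_k)\subset\CM_k.
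\]

Choose a point of $\CM_1$ with label in $\mathbb B$. For $f\in\CM_{k-1}$, translate this point so that its pole is at $1+\max\operatorname{Re}(\text{poles of }f)$, or at $0$ if $k=1$, and glue it to $f$. This defines the stabilization map
\[
  \sigma\colon\CM_{k-1}\to\mathcal V_k\subset\CM_k.
\]
By factorization, $\mathcal V_k$ is homeomorphic to the product of $\CM_{k-1}$, an open half-plane, and $\rho^{-1}(\{0\}\times\mathbb B)\subset\CM_1$. The last factor is contractible by Lemma~\ref{lem:retract}(1). Hence
\begin{equation}\label{eq:V}
  \sigma\colon\CM_{k-1}\to\mathcal V_k\ \text{ is a homotopy equivalence.}
\end{equation}
In the same way $W_k\simeq\CQ_{k-1}$ and $W_k\cap\Rat_k\simeq\Rat_{k-1}$.

Gluing bundles which are trivialized outside two disjoint half-planes corresponds to the loop sum of their classifying maps. So $\iota_k\circ\sigma$ is homotopic to $\iota_{k-1}$ followed by the translation $\Omega^3_{k-1}K\simeq\Omega^3_kK$. We get a map $\iota_\infty\colon\CM_\infty\to\Omega^3_0K$, where $\CM_\infty$ is the mapping telescope of the maps $\sigma$.

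\begin{Theorem}[Gravesen {\cite[\S7]{Gra}}]\label{thm:grav}
The map $\iota_\infty$ is an isomorphism on integral homology. The same holds for the map from the space of based rational maps into a flag variety $G/B$ to $\Omega^2(G/B)$, in the limit where every component of the degree tends to infinity.
\end{Theorem}

In \cite{Gra} the space $\CM_k$ appears as the space of based holomorphic maps $\BP^1\to\Omega K$. The limit there is formed as it is here, by adding a fixed principal part away from the other poles.

\subsection{A vanishing lemma}
We use Poincar\'e--Lefschetz duality in the following form. If $X$ is a smooth variety of pure dimension, $\mathcal V\subset X$ is open, and $\CE$ is a local system of abelian groups, then
\begin{equation}\label{eq:PL}
  H_d(X,\mathcal V;\CE)\cong H_c^{2\dim X-d}(X\setminus\mathcal V;\CE).
\end{equation}
Consider the following assertion, which is empty for $n=0$.
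\begin{itemize}
\item[$(\mathrm R_n)$] The inclusion $W_n\cap\Rat_n\subset\Rat_n$ is $((2N-1)n-1)$-connected.
\end{itemize}

\begin{Lemma}\label{lem:vanish}
Let $k=j+n$ and assume $(\mathrm R_n)$. Let $X$ be a smooth variety of pure dimension. Let $\rho\colon X\to\CQ_k$ be a morphism which is a locally trivial fibration over $D\cdot\Rat_n$ for every $D\in\BA^{(j)}$. Put $X_j=\rho^{-1}(\CQ_{k,j})$. Then for every local system $\CE$ on $X$,
\[
  H_c^{2\dim X-d}\bigl(X_j\setminus\rho^{-1}(W_k);\CE\bigr)=0
  \qquad\text{if }\ d<2\codim X_j+(2N-1)n.
\]
\end{Lemma}

\begin{proof}
Fix $D$, and put $W_D=\{r\in\Rat_n\mid D\cdot r\in W_k\}$. A simple root of $Dr_0$ with nonzero label is not a root of $D$. So $W_D$ consists of those $r\in W_n\cap\Rat_n$ whose rightmost pole lies strictly to the right of all roots of $D$. Moving this pole to the right, we see that $W_D\subset W_n\cap\Rat_n$ is a homotopy equivalence. We have $\dim\Rat_n=(N+1)n$. Hence $(\mathrm R_n)$ and \eqref{eq:PL} show that, for every local system $\mathcal H$ on $\Rat_n$,
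\[
  H^i_c(\Rat_n\setminus W_D;\mathcal H)=0\qquad\text{for }\ i>2(N+1)n-(2N-1)n.
\]

We may assume that the fibers of $\rho$ over $D\cdot\Rat_n$ are nonempty. Let $e(D)$ be their common dimension. The sheaves $R^t\rho_!\CE$ are local systems on $D\cdot\Rat_n$, and they vanish for $t>2e(D)$. By the Leray spectral sequence, the compactly supported cohomology of $\rho^{-1}(D\cdot(\Rat_n\setminus W_D))$ vanishes in degrees above
\[
  2e(D)+2(N+1)n-(2N-1)n.
\]

Now partition the image of $X_j\to\BA^{(j)}$ into finitely many locally closed subvarieties $T$, on each of which $e(D)$ is a constant $e$. We have $\dim T+(N+1)n+e\le\dim X_j$. Apply the Leray spectral sequence to the projection to $T$. It shows that the part of $X_j\setminus\rho^{-1}(W_k)$ over $T$ has no compactly supported cohomology in degrees above $2\dim X_j-(2N-1)n$. The long exact sequences of the partition give the same bound for the whole space.
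\end{proof}

\subsection{Projective spaces}
The next lemma is known \cite{Seg,CCMM}. We include the short argument for $N\ge2$.

\begin{Lemma}\label{lem:rat}
Assertion $(\mathrm R_n)$ holds for all $n$.
\end{Lemma}

\begin{proof}
Let $N=1$. By \cite[Proposition~1.1]{Seg}, the map $\Rat_n\to\Omega^2_n\BP^1$ is $n$-connected for every $n$. These maps are compatible with stabilization. Therefore $\Rat_{n-1}\to\Rat_n$ is $(n-1)$-connected.

Let $N\ge2$. Each $\Rat_n$ is the complement of a subvariety of codimension $N$ in an affine space, so it is simply connected. Thus it suffices to prove that $H_d(\Rat_k,W_k\cap\Rat_k;\BZ)=0$ for $d<(2N-1)k$. We argue by induction on $k\ge1$.

Both $\CQ_k$ and $W_k$ are contractible, so $H_c^*(\CQ_k\setminus W_k)=0$ by \eqref{eq:PL}. Let $C$ be the union of the subsets $\CQ_{k,j}\setminus W_k$ with $j\ge1$. It is closed in $\CQ_k\setminus W_k$, with complement $\Rat_k\setminus W_k$. Hence
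\[
  H_d(\Rat_k,W_k\cap\Rat_k)\cong H_c^{2\dim\CQ_k-(d+1)}(C).
\]
Apply Lemma~\ref{lem:vanish} to the identity map of $\CQ_k$ and to each $j\ge1$. The right hand side vanishes if $d+1<2Nj+(2N-1)(k-j)$ for all $j\ge1$, that is, if $d<(2N-1)k$.
\end{proof}

\subsection{General case}

\begin{Proposition}\label{prop:sigma}
For every $k\ge1$ the map $\sigma\colon\CM_{k-1}\to\CM_k$ is $(ck-1)$-connected.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:trivial} and Lemma~\ref{lem:rat}, we can apply Lemma~\ref{lem:vanish} to $\rho\colon\CM_k\to\CQ_k$ for every $j$. By Proposition~\ref{prop:codim},
\[
  2\codim\CM_{k,j}+(2N-1)(k-j)\ \ge\ 2bj+(2N-1)(k-j)\ \ge\ ck.
\]
Combining the strata and using \eqref{eq:PL}, we obtain
\begin{equation}\label{eq:rel}
  H_d(\CM_k,\mathcal V_k;\CE)=0\qquad\text{for }d<ck\text{ and every local system }\CE.
\end{equation}

By Proposition~\ref{prop:codim} the Zariski open subset $\CM_{k,0}$ is dense. By Lemma~\ref{lem:retract} it is homotopy equivalent to $\Rat_k$. Hence $\CM_k$ is connected, and $\pi_1(\Rat_k)\to\pi_1(\CM_k)$ is surjective.

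If $N\ge2$, all the spaces $\CM_k$ are therefore simply connected. The assertion follows from \eqref{eq:V}, \eqref{eq:rel} and the relative Hurewicz theorem.

If $N=1$, then $c=1$. The resultant identifies $\pi_1(\Rat_k)$ with $\BZ$ \cite[\S6]{Seg}. So $\pi_1(\CM_k)$ is cyclic and equals $H_1(\CM_k)$. By \eqref{eq:rel}, the map $\sigma$ is surjective on $\pi_1$ for $k\ge2$ and bijective for $k\ge3$. This settles the cases $k\le2$. For $k\ge3$ we use \eqref{eq:rel} with coefficients in $\BZ[\pi_1(\CM_k)]$, and apply the relative Hurewicz theorem to the universal covers.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $K$ be a compact, simply connected, simple Lie group, and let $c$ be as in \eqref{eq:c}. For every $k\ge0$ the map $\iota_k\colon\CM_k\to\Omega^3_kK$ is $(c(k+1)-1)$-connected.
\end{Theorem}

\begin{proof}
By Proposition~\ref{prop:sigma}, the map $\CM_k\to\CM_\infty$ is $(c(k+1)-1)$-connected. It remains to show that the homology equivalence $\iota_\infty$ of Theorem~\ref{thm:grav} is a weak homotopy equivalence. The space $\Omega^3_0K$ is an $H$-space, so it is simple, that is, its fundamental group acts trivially on all its homotopy groups. By Whitehead's theorem for simple spaces, it suffices to check that $\CM_\infty$ is simple.

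For $N\ge2$ it is simply connected. Let $N=1$, so that $K=\Sp(n)$. For $k\ge2$ we have
\[
  \pi_1(\CM_k)=H_1(\CM_k)=H_1(\Omega^3_0K)=\pi_4(K)=\BZ/2.
\]
The circle of loop rotations acts on $\CM_k$ and preserves $\Rat_k$. With a suitable orientation it acts there by $(q_0,q_1)\mapsto(q_0,tq_1)$, which multiplies the resultant by $t^k$. Hence its orbit represents $k$ times the generator of $\pi_1(\CM_k)$. An orbit of a circle action acts trivially on all homotopy groups. So $\CM_k$ is simple for every odd $k\ge3$, and therefore $\CM_\infty$ is simple.
\end{proof}

\begin{Corollary}
We have $\pi_i(\CM_k)\cong\pi_{i+3}(K)$ for $1\le i\le c(k+1)-2$. In particular, $\CM_k$ is $(c-1)$-connected for every $k$.\qed
\end{Corollary}

\begin{Remark}
The space $\CM_1$ is the product of $\BC^2$ and the minimal nilpotent orbit. Thus for $k=1$ the theorem says, for example, that $E_8/E_7\to\Omega^3_1E_8$ is $23$-connected.

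When the rank of a classical group tends to infinity, $\CM_k$ tends to $BO(k)$, $BU(k)$ or $B\Sp(k)$, for $K=\Sp(n)$, $\SU(n)$ or $\Spin(n)$ respectively; see \cite{Kir,Tian}. The maps from these spaces to $BO$, $BU$ and $B\Sp$ are $k$-, $(2k+1)$- and $(4k+3)$-connected. By Theorem~\ref{thm:main}, the same ranges hold already in the smallest ranks of \eqref{eq:c}.
\end{Remark}

\subsection{Optimality}

\begin{Theorem}\label{thm:sharp}
Suppose that $K\ne G_2,F_4$. Then for every $k\ge0$ the map $\iota_k$ is not $c(k+1)$-connected.
\end{Theorem}

\begin{proof}
It suffices to find a nonzero cohomology class of degree $c(k+1)$ on $\Omega^3_kK$ whose pullback to $\CM_k$ is zero.

First let $K=\Sp(n)$. We use the index bundle, as in \cite{AJ}. The Dirac operator coupled to the standard representation is real, and its index defines a map $\Omega^3\Sp(n)\to\BZ\times BO$. This map is additive under the loop sum. By Bott periodicity it is an isomorphism on $\pi_1=\BZ/2$. So the class $w_{k+1}$ of the index is nonzero on the torus obtained by summing $k+1$ copies of the nontrivial loop. On $\CM_k$, on the other hand, the cokernel of the Dirac operator vanishes, and the index is a real vector bundle of rank $k$. Hence $w_{k+1}$ vanishes there.

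In the remaining cases $N=b+1$ and $c=2b$. We use rational coefficients. For $m\ge1$ the subvariety $Y_m=\CM_{m,m}=\{q_1=\dots=q_N=0\}$ is closed, has codimension at least $bm$, and is disjoint from $\mathcal V_m$. Let $\eta_m\in H^{cm}(\CM_m)$ be the sum of the classes of its components of codimension exactly $bm$. By construction and \eqref{eq:V}, we have $\sigma^*\eta_m=0$.

We claim that $\eta_1\ne0$. By Lemma~\ref{lem:retract}, $\CM_1\setminus Y_1\simeq\Rat_1\simeq S^{c+1}$. Hence
\[
  H^c(\CM_1,\CM_1\setminus Y_1)\xrightarrow{\ \sim\ }H^c(\CM_1).
\]
The components of $Y_1$ of codimension $b$ form a basis of the left hand side. The right hand side is $H^c(\Omega^3_1K)$ by Theorem~\ref{thm:main}. It is nonzero, because $\pi_{c+3}(K)\otimes\BQ\ne0$ for the groups under consideration. This proves the claim.

Choose $m$ disjoint discs in $\BA^1$, and consider the open subset of $\CM_m$ where each disc contains one pole. By factorization it is a product of $m$ open subsets of $\CM_1$, each homotopy equivalent to $\CM_1$. By \eqref{eq:glue}, it meets $Y_m$ in the product of the corresponding open subsets of $Y_1$. So $\eta_m$ restricts to $\eta_1^{\otimes m}$, and $\eta_m\ne0$.

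Take $m=k+1$. Since $c\ge2$, Theorem~\ref{thm:main} shows that $\iota_{k+1}^*$ is an isomorphism in degree $c(k+1)$. The class on the loop space corresponding to $\eta_{k+1}$ is nonzero, and it vanishes on $\CM_k$.
\end{proof}

\section{Monopoles and calorons}\label{sec:mono}

In this section the Kac--Moody algebra is of finite or untwisted affine type. As before, $Z^\gamma$ is the space of based maps of degree $\gamma$ to its flag scheme $\Fl$. In finite $ADE$ type, $Z^\gamma$ is the Coulomb branch of the unframed quiver gauge theory with dimension vector $(\gamma_i)$ \cite[Theorem~3.1]{BFN}. In affine type it is the space of parabolic bundles whose partial compactification appears in \cite[Theorem~3.22]{BFN}. Theorem~\ref{thm:flat} holds in finite type as well \cite{BFGM}.

Fix a vertex $i$ with $\gamma_i\ge1$. The space $Z^{\alpha_i^\vee}$ is $\Rat_1=\BA^1\times\BC^\times$, with $N=1$. We glue a fixed point of this space, translated to the right of the roots of all the polynomials $\Delta_l(f)$. This defines a stabilization map $\sigma_i\colon Z^{\gamma-\alpha_i^\vee}\to Z^\gamma$.

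\begin{Theorem}\label{thm:zastava}
The relative homology of $\sigma_i$, with arbitrary local coefficients, vanishes in degrees less than $\gamma_i$. In finite type, the map $Z^\gamma\to\Omega^2_\gamma(G/B)$ is bijective on integral homology in degrees less than $\min_l\gamma_l$, and surjective in that degree.
\end{Theorem}

\begin{proof}
We repeat the proof of \eqref{eq:rel} with $V=V(\Lambda_i)$, with the chain consisting of the single vertex $i$, and with $N=b=1$ and $k=\gamma_i$. Formula \eqref{eq:unip} holds for $u\in N_-$, since $\Lambda_i$ is the only weight of $V$ above $\Lambda_i-\alpha_i$. We record the other polynomials $D_l=\Delta_l(f)$ as parameters, so that $\rho$ becomes a map
\[
  \rho\colon Z^\gamma\to\CQ_k\times\prod_{l\ne i}\BA^{(\gamma_l)}.
\]
In the definition of $W_k$ we require in addition that the rightmost root of $q_0$ lie strictly to the right of the roots of all the $D_l$. Then $\sigma_i$ is a homotopy equivalence onto $\rho^{-1}(W_k)$, as in \S\ref{subsec:sigma}.

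In Proposition~\ref{prop:trivial}, the group $A$ is the root subgroup of $\alpha_i$. It fixes the base point of $\Fl$. It also preserves the $D_l$, because the corresponding $\SL(2)$ acts trivially on the functionals $v_{\Lambda_l}^*$ with $l\ne i$. A generic element of $A$ moves the roots of $r_0$ away from the roots of $D$ and of all the $D_l$. So the same proof shows that $\rho$ is locally trivial over $D\cdot\Rat_n\times\{(D_l)\}$.

The proof of Lemma~\ref{lem:minor} shows that $D$ divides $\Delta_i(f)$, and that each root of $D$ is a root of some $D_l$. As in Proposition~\ref{prop:codim}, Theorem~\ref{thm:flat} then implies that the locus $\deg D=j$ has codimension at least $j$. No lifting is needed here.

Finally, the proof of Lemma~\ref{lem:vanish} applies with the parameter $D$ replaced by $(D,(D_l))$. It gives the vanishing in degrees less than $\min_j\,(2j+(k-j))=k$. This proves the first assertion. The second follows from the first and Theorem~\ref{thm:grav}.
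\end{proof}

\end{document}
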